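\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\Wone}{\mathrm{W[1]}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\title{Flat Subspaces and Tight Hardness for\\ Robust Subspace Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Robust subspace approximation asks for a $k$-dimensional subspace $F\subset\R^d$ with the least total loss $\sum_i M(\dist(a_i,F))$ on given points $a_1,\ldots,a_n$, where $M$ grows more slowly than the square. We study how well this can be done in polynomial time when $k$ is part of the input. Our lower bounds hold for every fixed $\eps>0$, already for hyperplanes, and assume only that $\FPT\ne\Wone$.
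\begin{enumerate}
\item The sum of distances cannot be approximated within $n^{1/4-\eps}$. For hyperplanes the exponent $1/4$ is optimal.
\item For each $p<2$, the sum of $p$-th powers of distances cannot be approximated within $n^{(2-p)/4-\eps}$. The same holds for every loss of growth at most $p$; for the Huber loss the factor is $n^{1/4-\eps}$.
\item The $\ell_p\to\ell_2$ distortion of a subspace of $\R^n$ cannot be approximated within $n^{1/(2p)-1/4-\eps}$, for any $p\in[1,2)$. This is optimal for $p=1$. The earlier worst-case bound, due to Bhattiprolu (2026), is $2^{\log^{1-\eps}n}$ for $p=1$.
\end{enumerate}
All three follow from one deterministic reduction from \textsf{Clique}. It outputs a subspace that either contains a $0/1$ vector with at most $\sqrt n$ ones, or has the mass of every vector spread over $n^{1-\eps}$ coordinates. The analysis uses the polynomial Freiman--Ruzsa theorem, and no PCP.
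\end{abstract}

\section{Introduction}

An instance of \textsf{Subspace Approximation} consists of points $a_1,\ldots,a_n\in\R^d$, the rows of a matrix $A$, and an integer $k$. The cost of a $k$-dimensional linear subspace $F$ is $\sum_i M(\dist(a_i,F))$, and the task is to minimize it. The loss $M(x)=x^2$ gives principal component analysis. Losses of slower growth, such as $|x|^p$ with $p<2$ or the Huber loss, are used because they limit the influence of outliers.

For small $k$ there are approximation schemes. Following \cite{SV,DV,FL}, Clarkson and Woodruff \cite{CW} obtained a $(1+\eps)$-approximation for rational $p\in[1,2)$, in time linear in the number of nonzeros of $A$ plus $(n+d)\poly(k/\eps)+\exp(\poly(k/\eps))$. They also showed that a $(1+1/\poly(d))$-approximation is NP-hard. This leaves open whether the exponential term can be avoided by settling for a constant factor, or a logarithmic one, or a small power of $n$.

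For $p>2$ the answer is known. Deshpande, Tulsiani and Vishnoi \cite{DTV} gave a polynomial-time constant-factor approximation, and their constant is optimal \cite{DTV,GRSW}. For $p<2$ the known polynomial-time algorithms lose polynomial factors.

The difficulty is already present for $k=d-1$. A hyperplane with unit normal $x$ has signed distances $Ax$. If $A$ has orthonormal columns spanning $V\subset\R^n$, then fitting a hyperplane amounts to computing the \emph{distortion}
\[
\Delta_{p\to2}(V)\equiv\max_{f\in V\setminus\{0\}} n^{1/p-1/2}\,\norm{f}_2/\norm{f}_p .
\]
Bhattiprolu \cite{Bh} recently showed that $\Delta_{1\to2}$ cannot be approximated within $2^{\log^{1-\eps}n}$ unless NP has randomized quasipolynomial-time algorithms, and raised the case of fixed $p\in(1,2)$ as an open problem. Earlier super-constant bounds relied on the Small-Set Expansion Hypothesis \cite{BBHKSZ}. There is also average-case evidence that sparse vectors in a subspace become hard to detect at sparsity $\sqrt n$ \cite{MW,DKWB}.

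More is known when sparsity is measured by Hamming weight. Bhattiprolu, Guruswami, Lee and Ren \cite{BGLR} proved almost-polynomial hardness over the reals, and Hair and Sahai \cite{HS} proved NP-hardness within $n^{1-\eps}$ over every field. These results do not transfer, since a vector with many nonzero entries can have nearly all of its mass on a few of them.

\subsection{Our Contributions}

Our main theorem shows that a subspace with a sparse Boolean vector is hard to tell apart from one that is nearly as well spread as a random subspace.

\begin{definition}[flat]
A subspace $V\subset\R^n$ is \emph{$\eps$-flat} if every nonzero $f\in V$ has more than $n^{1-\eps}$ entries of magnitude at least $n^{-1/2-\eps}\norm{f}_2$.
\end{definition}

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
For every $\eps>0$, unless $\FPT=\Wone$, no polynomial-time algorithm distinguishes subspaces of $\R^n$ that contain a nonzero $0/1$ vector with at most $\sqrt n$ ones from $\eps$-flat subspaces.
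\end{theorem}

The conclusion is strong enough to handle all the usual robust losses at once.

\begin{definition}[growth]
A loss $M$ has \emph{growth at most $p$} if it is even and nondecreasing on $[0,\infty)$, $M(0)=0<M(1)$, and there is a constant $C$ with $M(a)\le C(a/b)^pM(b)$ for all $a\ge b\ge1$.
\end{definition}

The Huber, $L_1$--$L_2$ and Fair losses have growth at most $1$. The Cauchy and Tukey losses have growth at most $p$ for every $p>0$.

\begin{theorem}[A version of Theorem~\ref{thm:loss}]
Let $M$ have growth at most $p\in(0,2)$, and let $\eps>0$. Unless $\FPT=\Wone$, \textsf{Subspace Approximation} has no polynomial-time $n^{(2-p)/4-\eps}$-approximation, even when $k=d-1<n$.
\end{theorem}

Since $k<n$, the factor $k^{(2-p)/4-\eps}$ is ruled out as well. So the two sides of $p=2$ are very different: a constant factor is achievable above it, and a polynomial factor is unavoidable below it. We obtain the corresponding bound for $\Delta_{p\to2}$ in Corollary~\ref{cor:dist}.

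For $p=1$ the exponent cannot be raised. A simple variant of the $\ell_\infty/\ell_1$ relaxation of \cite{SWW,DH} fits a hyperplane within a factor $O(n^{p(2-p)/4})$ for $p\in[1,2)$, which is $O(n^{1/4})$ at $p=1$. We include the argument in \S\ref{sec:alg}, only to establish tightness.

\begin{remark}
We do not prove NP-hardness. The assumption $\FPT\ne\Wone$ says that $R$-\textsf{Clique} on $N$ vertices has no algorithm with running time $g(R)N^{O(1)}$. It rules out polynomial time for our instances, but not quasipolynomial time, and in this respect our bound is incomparable with that of \cite{Bh}. For $1<p<2$, the exponents in the upper and lower bounds differ by a factor of $p$.
\end{remark}

\subsection{Technical Overview}

We need an instance of size $N^{O(1)}$, with the exponent independent of $R$, in which a sparse vector specifies all $R\log N$ bits of a clique.

\subsubsection{Storing a clique in a permutation}
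Encode each vertex by a codeword of length $m=O(\log N)$. A clique gives an $m\times R$ matrix. After its rows are sorted, only $2^{O(m)}$ matrices are possible, and we try them all. The remaining information is in the sorting permutation $\pi$. A similar trade of labels for a histogram and a permutation appears in the lower bound of Cygan et al.\ \cite{CFG} for \textsf{Subgraph Isomorphism}.

We represent $\pi$ by the indicator function of the pairs of strings $(x,x')$, over a constant alphabet, such that $x'$ is $x$ rearranged by $\pi$. This function has $n=2^{O(m)}$ entries, of which $\sqrt n$ are ones. The statement that $\pi$ carries a given codeword to a given sorted column makes the function invariant under a group of unitary operators, familiar from Schur--Weyl duality. Invariance is a linear condition. We use one invariant function for each edge, and require that their sum be the same between every two parts of the graph.

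\subsubsection{From slight compressibility to small doubling}
Suppose that some solution has almost all its mass on $n^{1-\eps}$ entries. This is far from the sparsity $\sqrt n$ of an intended solution, and a direct use of an inverse theorem would lose too much. Instead we let each letter of the alphabet be a vector of length $t$. Fixing some of the $t$ coordinates turns a solution into a solution for smaller $t$. It follows that the least effective support size is supermultiplicative in $t$, and so at some scale it is almost multiplicative. There we use dependent random choice, in the manner of \cite{Go}, to find an exact solution concentrated on a set of very small doubling. The polynomial Freiman--Ruzsa theorem \cite{GGMT} covers this set by few cosets of a subspace $H$. That theorem has been used to recognize stabilizer states in quantum property testing \cite{AD}, which is a related task.

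\subsubsection{From a subspace to a clique}
The invariances make $H$ approximately closed under entrywise products. An analysis like that of the long code test \cite{BGS} shows that $H$ essentially ties together a linear number of pairs of positions. An uncertainty principle, as in \cite{DS}, shows that these pairs respect the codewords of every edge of significant weight. The distance of the code then leaves at most one vertex in each part, and these vertices form a clique.

\section{Notation and Terminology}

We write $\norm{\cdot}$ for the Euclidean norm and for the operator norm, $[m]=\{1,\ldots,m\}$, $\F=\F_3$, and $\omega=e^{2\pi i/3}$. Logarithms are to base $3$. For vectors over $\F$, $|x|$ is the Hamming weight, $x\circ y$ is the entrywise product, and $D_x$ is the diagonal matrix of $x$. The \emph{mass} of a vector on a set of coordinates is the sum of its squared magnitudes there.

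In \textsf{Multicolored Clique}, the input is a graph $\Gamma$ with $N$ vertices, partitioned into $R\ge2$ independent sets, and the question is whether $\Gamma$ has a clique of size $R$. This is $\Wone$-hard with parameter $R$ \cite{FHRV}. Let $E\ne\emptyset$ be the edge set, and $E_{rr'}$ the set of edges between parts $r$ and $r'$.

We use three known results.

\begin{fact}[Gowers, Green, Manners and Tao {\cite[Theorem 1.1]{GGMT}}]\label{fact:pfr}
There is an absolute constant $C_0$ such that, if $X\subset\F^w$ is nonempty, $K\ge2$ and $|X-X|\le K|X|$, then $X$ is covered by at most $K^{C_0}$ cosets of a subspace $H$ with $|H|\le|X|$.
\end{fact}

The theorem in \cite{GGMT} is stated for $X+X$. The Pl\"unnecke--Ruzsa inequality \cite{TV} gives $|X+X|\le K^2|X|$, and hence the form above.

\begin{fact}[Linearity test \cite{BLR}; see {\cite[Ch.~2]{Gol}}]\label{fact:blr}
If $\beta\colon\F^\nu\to\F$ violates $\beta(x+y)=\beta(x)+\beta(y)$ on a fraction $\rho$ of the pairs, then it differs from some linear form on at most a fraction $6\rho$ of the points.
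\end{fact}

(The bound is $2\rho$ when $\rho<1/6$, and is trivial otherwise.)

\begin{fact}[From the bounded differences inequality \cite{McD}]\label{fact:conc}
If $\Omega\subset\F^\nu$ has density $\rho$, then the expected Hamming distance from a uniform point to $\Omega$ is at most $\sqrt{(\nu/2)\ln(1/\rho)}$.
\end{fact}

\section{Invariant Subspaces}\label{sec:constr}

Fix $\gamma\in(0,1)$, a finite alphabet $\Sigma$, and an integer $m$. Suppose each vertex $u$ has a codeword $c(u)\in\Sigma^m$, and that the codewords of distinct vertices agree in at most $\gamma m$ places. A \emph{template} is a matrix $b\in\Sigma^{m\times R}$ whose rows are in lexicographic order. Until \S\ref{sec:hard} we work with one fixed template.

Let $G_t=\F^{2m\times t}$. Rows $1,\ldots,m$ are \emph{left} rows, and the others are \emph{right} rows. We view $\C^{G_t}$ as the tensor product of $2m$ copies of $\C^{\F^t}$, one for each row.

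\begin{definition}[invariant]
For $I\subset[2m]$ and a unitary $U$ on $\C^{\F^t}$, let $U_I$ act as $U$ on each left row in $I$, as the complex conjugate $\overline U$ on each right row in $I$, and as the identity on the other rows. A function $f\in\C^{G_t}$ is \emph{$I$-invariant} if $U_If=f$ for every unitary $U$.
\end{definition}

A vertex $u$ in part $r$ labels left row $i$ with $c(u)_i$, and right row $m+j$ with $b_{jr}$. For $\alpha\in\Sigma$, let $I(u,\alpha)$ be the set of rows that $u$ labels with $\alpha$.

\begin{definition}[$V_t$]
Let $V_t$ be the space of tuples $f=(f_e)_{e\in E}$, with $f_e\in\C^{G_t}$, such that:
\begin{enumerate}[(V1)]
\item $f_e$ is $I(u,\alpha)$-invariant for both endpoints $u$ of $e$ and all $\alpha\in\Sigma$;
\item $\sum_{e\in E_{rr'}}f_e$ is the same function for all $r<r'$.
\end{enumerate}
For nonzero $f\in V_t$, let $\mu_f$ be the distribution on $G_t$ with $\mu_f(x)=\sum_e|f_e(x)|^2/\norm f^2$.
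\end{definition}

The sets $I(u,\alpha)$ partition $[2m]$ as $\alpha$ varies, so every $f_e$ is also $[2m]$-invariant.

\begin{lemma}\label{lem:eqs}
$V_t$ is the solution space of a linear system with integer coefficients, which can be written down in time $\poly(|E|,|\Sigma|,3^{mt})$.
\end{lemma}

\begin{proof}
Every unitary is $\exp(Y)$ for a skew-Hermitian $Y$, and then $\overline Y=-Y^\top$. So $f$ is $I$-invariant if and only if, for all skew-Hermitian $Y$,
\[
\sum_{\text{left }i\in I}Y^{(i)}f-\sum_{\text{right }i\in I}(Y^\top)^{(i)}f=0,
\]
where the superscript gives the row on which the matrix acts. The left side is complex-linear in $Y$, and the skew-Hermitian matrices span all matrices over $\C$. It is therefore equivalent to impose the equation for the $9^t$ matrix units.
\end{proof}

\begin{lemma}\label{lem:yes}
If $\Gamma$ has an $R$-clique, then for some template, $V_t$ contains a $0/1$ vector with exactly $\binom R23^{mt}$ ones.
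\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_R$ be the clique, with $u_r$ in part $r$. Obtain $b$ by sorting the rows of the matrix with columns $c(u_1),\ldots,c(u_R)$, and say that row $i$ moves to place $\pi(i)$. Let $\phi$ be the indicator of those $x\in G_t$ in which row $i$ equals row $m+\pi(i)$ for all $i\in[m]$. Then $\phi$ is the tensor product, over these pairs of rows, of the vector $\sum_{a\in\F^t}e_a\otimes e_a$, which is fixed by $U\otimes\overline U$. Each $u_r$ gives the two rows of a pair the same label, so $\phi$ is $I(u_r,\alpha)$-invariant. Put $f_e=\phi$ for the edges of the clique, and $f_e=0$ for the others.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $f\in V_t$ be nonzero.
\begin{enumerate}[i.]
\item $\mu_f$ is unchanged when one bijection $\F^t\to\F^t$ is applied to all the rows.
\item Fixing the values of all but $t'$ of the columns gives an element of $V_{t'}$, which we call a \emph{fiber} of $f$. The distribution of a nonzero fiber is the corresponding conditional distribution of $\mu_f$.
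\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $[2m]$-invariance with $U$ a permutation matrix. For (ii), use unitaries that act as the identity on the fixed columns to get (V1); condition (V2) holds pointwise.
\end{proof}

\section{From Compressibility to Small Doubling}

\begin{definition}[$s(t,\eta)$]
For $\eta\in(0,1)$, let $s(t,\eta)$ be the least size of a set $S\subset G_t$ such that $\mu_f(S)\ge1-\eta$ for some nonzero $f\in V_t$. If $V_t=\{0\}$, let $s(t,\eta)=\infty$.
\end{definition}

Note that $s(t,\eta)$ can only grow as $\eta$ decreases.

\begin{lemma}\label{lem:super}
\begin{enumerate}[i.]
\item If the marginal of some $\mu_f$ on $t$ of its columns gives probability at least $1-\eta$ to a set $Y$, then $|Y|\ge s(t,\eta)$.
\item If $f\in V_{t+t'}$ and $\mu_f(S)\ge1-\eta\eta'$, then there is a set $Y\subset G_{t'}$ with $|Y|\le|S|/s(t,\eta)$ that contains the last $t'$ columns with probability at least $1-\eta'$.
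\item $s(t+t',\eta\eta')\ge s(t,\eta)\,s(t',\eta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closure}, the marginal in (i) is a mixture of distributions of nonzero fibers, and one of these gives $Y$ probability at least $1-\eta$.

For (ii), let $Y$ be the set of values $y$ of the last $t'$ columns that have positive probability, and given which $S$ has probability at least $1-\eta$. By Markov's inequality, $Y$ has probability at least $1-\eta'$. For each $y\in Y$, the fiber at $y$ shows that at least $s(t,\eta)$ points of $S$ end in $y$.

Claim (iii) follows from (i) and (ii).
\end{proof}

The next lemma is the heart of the proof. For a positive integer $L$ and a value $0<\eta_0\le1/(4L)$, put
\begin{equation}\label{eq:params}
\ell\equiv L(L+3),\qquad T\equiv(L+3)^\ell,\qquad \eta_*\equiv\eta_0^{(2L+6)^\ell}.
\end{equation}
We regard an element of $G_{jt}$ as $j$ \emph{blocks}, each in $G_t$.

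\begin{lemma}\label{lem:pure}
Suppose $s(T,\eta_*)\le|G_T|^{1-\gamma}$. Then there are $t\ge1$, a nonzero $g\in V_{3t}$, and a set $X\subset G_t$ such that, with $K\equiv|G_t|^{1/L}$:
\begin{enumerate}[(a)]
\item under $\mu_g$, the first block lies in $X$ with probability at least $1-\eta_0$;
\item $|X|\le K|G_t|^{1-\gamma}$ and $|X-X|\le K^4|X|$;
\item at least $|X|^2/K^3$ pairs $(x,x')\in X^2$ have $x\circ x'\in X-X$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Choosing a scale.} For $0\le j\le\ell$, let $t_j=(L+3)^j$ and $\eta_j=\eta_0^{(2L+6)^j}$, and define $a_j$ by $s(t_j,\eta_j)=|G_{t_j}|^{a_j}$. By Lemma~\ref{lem:super}(iii),
\[
s(t_{j+1},\eta_{j+1})\ge s(t_{j+1},\eta_j^{L+3})\ge s(t_j,\eta_j)^{L+3},
\]
so $0\le a_0\le\cdots\le a_\ell\le1-\gamma$. Pick $j<\ell$ with $a_{j+1}-a_j\le1/\ell$. Write $t=t_j$, $\eta=\eta_j$, $G=G_t$ and $s=s(t,\eta)\le|G|^{1-\gamma}$. Since $|G|^{(L+3)/\ell}=K$, there are a nonzero $f\in V_{(L+3)t}$ and a set $S$ with
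\[
\mu_f(S)\ge1-\eta^{2L+6},\qquad|S|\le Ks^{L+3}.
\]
Lemma~\ref{lem:super}(iii) also gives
\begin{equation}\label{eq:blocks}
s(it,\eta^i)\ge s^i\qquad\text{for all }i\ge1.
\end{equation}
Apply Lemma~\ref{lem:super}(ii), and \eqref{eq:blocks} with $i=L+2$. This yields a set $Z\subset G$ with $|Z|\le Ks$ that contains the last block with probability at least $1-\eta^{L+4}$.

\textbf{Choosing a fiber.} Write a sample from $\mu_f$ as $(x^1,x^2,x^3,y)$, where $y=(y^1,\ldots,y^L)$. By Lemma~\ref{lem:closure}(i), each $x^1+y^i$ is distributed as the last block. So if
\[
X_y\equiv\{x\in G: x+y^i\in Z\text{ for all }i\in[L]\},
\]
then $\Pr[x^1\notin X_y]\le L\eta^{L+4}$. Call $y$ \emph{bad} if $\Pr[x^1\notin X_y\mid y]>\eta^3/4$. By Markov's inequality, $y$ is bad with probability at most $4L\eta^{L+1}\le\eta^L$.

For $x,x'\in G$ let $Z_{x,x'}=(Z-x)\cap(Z-x')$, and call the pair \emph{thin} if $|Z_{x,x'}|<s/K^2$. Let $Y_0\subset G^L$ be the union of the Cartesian powers $(Z_{x,x'})^L$ over all thin pairs. Then
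\[
|Y_0|<|G|^2(s/K^2)^L=s^L.
\]
By \eqref{eq:blocks} and Lemma~\ref{lem:super}(i), $\Pr[y\in Y_0]<1-\eta^L$. So some $y$ of positive probability is neither bad nor in $Y_0$. Let $g\in V_{3t}$ be the fiber at this $y$, and let $X=X_y$.

\textbf{Checking the claims.} Claim (a) holds because $y$ is not bad. For the same reason, Lemma~\ref{lem:super}(i) gives $|X|\ge s$. Also $X\subset Z-y^1$, so $|X|\le Ks$.

If $x,x'\in X$, then every $y^i$ lies in $Z_{x,x'}$. As $y\notin Y_0$, the pair is not thin. Each $v\in Z_{x,x'}$ expresses $x-x'$ as the difference of the elements $x+v$ and $x'+v$ of $Z$. So every element of $X-X$ has at least $s/K^2$ such expressions, and
\[
|X-X|\le|Z|^2K^2/s\le K^4s\le K^4|X|.
\]
This proves (b).

Under $\mu_g$, the four variables $x^1$, $x^2$, $x^3$ and $x^3+x^1\circ x^2$ have the same distribution, by Lemma~\ref{lem:closure}(i). So all four lie in $X$ with probability at least $1-\eta^3$. By \eqref{eq:blocks}, at least $s^3$ triples have this property. They involve at least $s^3/|X|\ge|X|^2/K^3$ pairs $(x^1,x^2)$, which proves (c).
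\end{proof}

\section{Approximately Multiplicative Maps}

A linear map that preserves entrywise products can only copy coordinates. We need a version in which products are preserved with exponentially small probability.

\begin{lemma}\label{lem:mult}
For every $\delta>0$ there is $\zeta>0$ such that the following holds whenever $w\ge1/\zeta$ and $\kappa,\nu\le w$. Suppose $\Phi\in\F^{\kappa\times\nu}$ has linearly independent rows, and
\[
\Pr_{x,y\in\F^\nu}\bigl[\Phi(x\circ y)=\Phi x\circ\Phi y\bigr]\ge3^{-\zeta w}.
\]
Then $\rank(\Phi-P)\le\delta w$ for some matrix $P$ in which every row is zero or a standard unit vector.
\end{lemma}

\begin{proof}
For $x\in\F^\nu$ and $z\in\F^\kappa$, let $r(x,z)=\rank(\Phi D_x-D_z\Phi)$. Then
\begin{equation}\label{eq:r}
\begin{gathered}
r(x\pm x',z\pm z')\le r(x,z)+r(x',z'),\qquad
r(x\circ x',z\circ z')\le r(x,z)+r(x',z'),\\
r(x,0)\le|x|,\qquad r(0,z)=|z|.
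\end{gathered}
\end{equation}
The bound for products comes from the identity
\[
\Phi D_xD_{x'}-D_zD_{z'}\Phi=(\Phi D_x-D_z\Phi)D_{x'}+D_z(\Phi D_{x'}-D_{z'}\Phi),
\]
and the last equality uses the independence of the rows.

For fixed $x$, the event in the hypothesis has probability $3^{-r(x,\Phi x)}$. So the set $\Omega=\{x: r(x,\Phi x)\le2\zeta w\}$ has density at least $3^{-\zeta w}-3^{-2\zeta w}\ge3^{-2\zeta w}$. By Fact~\ref{fact:conc} and Markov's inequality, at least two thirds of all points are within distance $4\sqrt\zeta\,w$ of $\Omega$. Every $x\in\F^\nu$ is therefore a sum of two such points. Taking $\zeta\le1$ and using \eqref{eq:r}, we can choose for every $x$ a vector $\beta(x)$ with
\[
r(x,\beta(x))\le\Delta\equiv12\sqrt\zeta\,w.
\]
Using \eqref{eq:r} again, for all $x$ and $y$,
\begin{equation}\label{eq:hom}
|\beta(x+y)-\beta(x)-\beta(y)|\le3\Delta,\qquad|\beta(x\circ y)-\beta(x)\circ\beta(y)|\le3\Delta.
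\end{equation}

Apply Fact~\ref{fact:blr} to each coordinate of $\beta$. The violation probabilities sum to at most $3\Delta$, so there is a matrix $\Lambda$ for which $|\beta(y)-\Lambda y|$ has mean at most $18\Delta$. For any fixed $x$, averaging the first bound of \eqref{eq:hom} over $y$ gives $|\beta(x)-\Lambda x|\le39\Delta$. The second bound then gives
\[
|\Lambda(x\circ y)-\Lambda x\circ\Lambda y|\le120\Delta\qquad\text{for all }x,y.
\]
A row $\lambda^\top$ of $\Lambda$ contributes the bilinear form with matrix $D_\lambda-\lambda\lambda^\top$. A nonzero bilinear form over $\F$ is nonzero on at least $4/9$ of all pairs. So all but $270\Delta$ of the rows have $D_\lambda=\lambda\lambda^\top$, which means that $\lambda$ is zero or a standard unit vector. Obtain $P$ from $\Lambda$ by setting the other rows to zero.

For $x\in\Omega$ we have $|\Phi x-\beta(x)|\le2\Delta$, by \eqref{eq:r}. So $\Phi-P$ maps $\Omega$ into the Hamming ball of radius $311\Delta$ about the origin. The image of $\Omega$ has at least $3^{\rank(\Phi-P)-2\zeta w}$ points. When $\zeta$ is small enough in terms of $\delta$, the ball has at most $3^{\delta w/2}$ points and $2\zeta\le\delta/2$. The lemma follows.
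\end{proof}

\section{Recovering a Clique}

For a subset $X$ of a finite set $G$, let $\Pi_X$ denote the coordinate projection of $\C^G$ onto $X$.

\begin{lemma}\label{lem:overlap}
Let $U$ be a unitary on $\C^G$, and let $h\in\C^G\otimes\C^q$ be a nonzero vector fixed by $U\otimes\mathrm{Id}$. Suppose that $99\%$ of the mass of $h$ has its first index in a union of disjoint sets $X_1,\ldots,X_D$. Then $\norm{\Pi_{X_i}U\Pi_{X_j}}\ge1/(2D^2)$ for some $i,j$.
\end{lemma}

\begin{proof}
Take $\norm h=1$, let $\Pi=\sum_i\Pi_{X_i}$, and let all operators act on the first factor. Then $|\langle U\Pi h,\Pi h\rangle|\ge|\langle Uh,h\rangle|-2\norm{h-\Pi h}\ge0.8$. So $\norm{\Pi U\Pi}\ge0.8$, and the triangle inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:no}
Let $L$ be sufficiently large in terms of $\gamma$ and $|\Sigma|$ alone, and let $m\ge L$. Put $\eta_0=1/(400L|E|^3)$, and define $T$ and $\eta_*$ by \eqref{eq:params}. If $s(T,\eta_*)\le|G_T|^{1-\gamma}$, then $\Gamma$ has an $R$-clique.
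\end{lemma}

\begin{proof}
Let $\delta=\gamma/(40|\Sigma|)$. Take $t$, $g$ and $X$ from Lemma~\ref{lem:pure}, with $\norm g=1$. A block has $w=2mt$ entries, which we call \emph{positions}; a position is left or right according to its row. We have $K=3^{w/L}$ and $w\ge2L$. All constants in $O(\cdot)$ below are absolute.

\textbf{Step 1: a subspace nearly closed under products.} By Fact~\ref{fact:pfr} and Lemma~\ref{lem:pure}(b), $X$ is covered by $D=3^{O(w/L)}$ cosets of a subspace $H$ with $|H|\le|X|$. The codimension of $H$ is $\kappa\ge\gamma w-w/L$, and $X-X$ is covered by $D^2$ cosets. By Lemma~\ref{lem:pure}(c) and the pigeonhole principle, there are $z_1,z_2,z_3$ with
\[
\Pr_{x,y\in H}\bigl[(x+z_1)\circ(y+z_2)\in H+z_3\bigr]\ge K^{-3}D^{-4}.
\]
An affine system has no more solutions than the associated homogeneous system. Using this first in $x$ for fixed $y$, and then in $y$ for fixed $x$, we get
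\begin{equation}\label{eq:closed}
\Pr_{x,y\in H}[x\circ y\in H]\ge3^{-O(w/L)}.
\end{equation}
Choose $w-\kappa$ \emph{free} positions that parametrize $H$. The other $\kappa$ positions are \emph{dependent}, and $H=\{(x,\Phi x)\}$ for a matrix $\Phi\in\F^{\kappa\times(w-\kappa)}$. Then \eqref{eq:closed} bounds the probability that $\Phi(x\circ y)=\Phi x\circ\Phi y$.

\textbf{Step 2: $\Phi$ has nearly full rank.} Let $\cF=(\omega^{aa'}/\sqrt3)_{a,a'\in\F}$ be the Fourier matrix. For $I\subset[2m]$, let $\cF_I$ be the operator on the first block that applies $\cF$ at each position in a left row of $I$, and $\overline\cF$ at each position in a right row of $I$. It fixes every $I$-invariant $g_e$; take $U=\cF^{\otimes t}\otimes\mathrm{Id}$ in the definition.

The entries of $\cF_{[2m]}$ are $3^{-w/2}\omega^{B(x,y)}$, where $B(x,y)=\sum_i\pm x_iy_i$, with a plus sign at left positions and a minus sign at right positions. Its submatrix between two cosets of $H$ is $(3^{-w/2}\omega^{B(x,y)})_{x,y\in H}$, up to row and column factors of modulus one. Let $\rho$ be the rank of $B$ on $H$. Then $(\omega^{B(x,y)})_{x,y\in H}$ is the tensor product of a character table of order $3^\rho$ and an all-ones matrix of order $3^{w-\kappa-\rho}$. So the submatrix has norm $3^{w/2-\kappa-\rho/2}$.

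In the free coordinates, the matrix of $B$ on $H$ is $J_1+\Phi^\top J_2\Phi$, with $J_1$ and $J_2$ diagonal sign matrices. So $\rho\ge w-\kappa-\rank\Phi$, and the norm is at most $3^{(\rank\Phi-\kappa)/2}$. By Lemma~\ref{lem:pure}(a), we can apply Lemma~\ref{lem:overlap} to $g$ and the cosets that cover $X$. This gives
\[
\rank\Phi\ge\kappa-2\log(2D^2)\ge\gamma w-O(w/L).
\]

\textbf{Step 3: a matching.} Let $\Phi'$ consist of a maximal independent set of rows of $\Phi$. For $L$ large, \eqref{eq:closed} allows us to apply Lemma~\ref{lem:mult} to $\Phi'$. We get a matrix $P$ with $\rank(\Phi'-P)\le\delta w$, and so $\rank P\ge(\gamma-2\delta)w$.

Select $\rank P$ rows of $P$ that are distinct unit vectors. Each of them pairs a dependent position $j$ with a free position $i$. These pairs are disjoint, and form a matching $\tau$ with
\[
|\tau|\ge(\gamma-2\delta)w.
\]
Let $\partial x=(x_j-x_i)_{(i,j)\in\tau}$. On $H$ this map is given by rows of $\Phi'-P$, so it has rank at most $\delta w$. Hence $X$ is covered by at most $D'\equiv3^{\delta w}D$ level sets of $\partial$.

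\textbf{Step 4: heavy edges respect the matching.} Call an edge $e$ \emph{heavy} if $\norm{g_e}^2\ge100\eta_0$. By Lemma~\ref{lem:pure}(a), a heavy $g_e$ has $99\%$ of its mass on points whose first block is in $X$. Say that a pair in $\tau$ \emph{violates} $I\subset[2m]$ if exactly one of its positions is in a row of $I$, or if both are in rows of $I$ and they are on the same side. We claim:
\begin{equation}\label{eq:viol}
\text{if $e$ is heavy and $g_e$ is $I$-invariant, then at most $5\delta w$ pairs violate $I$.}
\end{equation}
Consider the submatrix of $\cF_I$ between two level sets of $\partial$. It is a tensor product, with one factor of norm at most $1$ for each pair and for each unmatched position. In the factor for a pair, the rows are indexed by the values $(a,a+z)$ and the columns by the values $(a',a'+z')$, where $z,z'$ are fixed.
\begin{itemize}
\item If exactly one position is in a row of $I$, the factor has one nonzero entry in each row and column, of modulus $3^{-1/2}$.
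\item If both are in rows of $I$, on the same side, the entries are $\frac13\omega^{\pm(aa'+(a+z)(a'+z'))}$. Up to row and column factors of modulus one, this is $\frac13\omega^{\pm2aa'}$.
\end{itemize}
In both cases the factor has norm $3^{-1/2}$. By Lemma~\ref{lem:overlap}, the number of violating pairs is at most $2\log(2D'^2)=4\delta w+O(w/L)$. This proves \eqref{eq:viol} for $L$ large.

\textbf{Step 5: one vertex in each part.} Suppose that distinct vertices $u,u'$ of the same part $r$ are both endpoints of heavy edges. Discard the pairs that violate $[2m]$, or some $I(u,\alpha)$, or some $I(u',\alpha)$. By \eqref{eq:viol}, the number of pairs remaining is at least
\[
(\gamma-2\delta)w-5\delta(2|\Sigma|+1)w\ge(\gamma-17|\Sigma|\delta)w>\gamma w/2.
\]
Each remaining pair joins a position in a left row $i$ to a position in a right row $m+j$. The vertex $u$ gives these two rows the same label, and so does $u'$. Thus $c(u)_i=b_{jr}=c(u')_i$. But the two codewords agree in at most $\gamma m$ rows, and these rows contain at most $\gamma mt=\gamma w/2$ positions. This is a contradiction.

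\textbf{Wrapup.} The heavy edges therefore use at most one vertex from each part, and each $E_{rr'}$ contains at most one heavy edge. Let $\phi$ be the common sum in (V2) for $g$. Some edge has $\norm{g_e}\ge|E|^{-1/2}$, and this edge is heavy. The other edges between the same two parts have norm less than $10\sqrt{\eta_0}$. By the choice of $\eta_0$,
\[
\norm\phi\ge|E|^{-1/2}-10|E|\sqrt{\eta_0}>10|E|\sqrt{\eta_0}.
\]
So $\phi$ is too long to be a sum over edges that are not heavy, and every $E_{rr'}$ contains a heavy edge. The heavy edges form an $R$-clique.
\end{proof}

\section{Hardness}\label{sec:hard}

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1/2)$. There is a deterministic algorithm that, given an instance $\Gamma$ of \textsf{Multicolored Clique}, runs in time $2^{2^{O(R)}}N^{O(1)}$ and outputs $n\ge N$ and a rational basis of a subspace $V\subset\R^n$ such that:
\begin{enumerate}[i.]
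\item if $\Gamma$ has an $R$-clique, then $V$ contains a nonzero $0/1$ vector with at most $\sqrt n$ ones;
\item otherwise, $V$ is $\eps$-flat.
\end{enumerate}
The constants in the running time depend only on $\eps$.
\end{theorem}

\begin{proof}
Let $\gamma=\eps/2$ and $|\Sigma|=\lceil4^{1/\gamma}\rceil$. Fix $L\ge4/\eps$ large enough for Lemma~\ref{lem:no}, and take $\eta_0$, $T$ and $\eta_*$ as in that lemma. Then $T$ depends only on $\eps$, and $\eta_*\ge N^{-O(1)}$. Let
\[
m=\max\{|\Sigma|^R,\ \lceil C_1\log N\rceil\},
\]
where the constant $C_1$ is large enough that $m\ge L$, $2^m\ge N$ and $\eta_*\ge3^{-\eps m}$.

A word in $\Sigma^m$ agrees in more than $\gamma m$ places with at most $2^m|\Sigma|^{(1-\gamma)m}\le2^{-m}|\Sigma|^m$ words. So a greedy search finds the $N$ codewords required in \S\ref{sec:constr}, in time $2^{O(m)}$. The number of templates is $\binom{m+|\Sigma|^R-1}{m}$, which lies between $|\Sigma|^R$ and $4^m$.

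Let $V$ be the direct sum, over all templates, of the spaces of real vectors in $V_T$. The number $n$ of coordinates is $|E|\,3^{2mT}$ times the number of templates. Since $|E|\le4^m$,
\[
4^R\,3^{2mT}\le n\le3^{2m(T+2)}.
\]
By Lemma~\ref{lem:eqs}, a basis of $V$ can be computed in time $2^{O(m)}$, which is within the claimed bound.

If there is a clique, Lemma~\ref{lem:yes} gives a $0/1$ vector with $\binom R23^{mT}\le2^R3^{mT}\le\sqrt n$ ones.

Suppose there is no clique. Take a nonzero $f\in V$, and let $S$ be the set of coordinates at which $f$ has magnitude at least $n^{-1/2-\eps}\norm f$. The other coordinates carry at most a fraction $n^{-2\eps}\le\eta_*$ of the mass. So for some template, the corresponding component $f'\in V_T$ of $f$ is nonzero and has at least a fraction $1-\eta_*$ of its mass on $S$. The points of $G_T$ that occur in $S$ then have probability at least $1-\eta_*$ under $\mu_{f'}$. By Lemma~\ref{lem:no}, and since $T\ge4/\eps$,
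\[
|S|\ge s(T,\eta_*)>3^{2mT(1-\gamma)}\ge3^{2m(T+2)(1-\eps)}\ge n^{1-\eps}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:loss}
Let $M$ have growth at most $p\in(0,2)$, and let $\eps>0$. Suppose that a polynomial-time algorithm, given $n$ rational points in $\R^d$ with $d\le n$, finds a hyperplane through the origin whose cost is at most $n^{(2-p)/4-\eps}$ times the optimum. Then $\FPT=\Wone$.
\end{theorem}

\begin{proof}
We may take $\eps$ small and rational, and $N$ large. Apply Theorem~\ref{thm:main} with $\eps'=\eps/4$. If $V=\{0\}$, there is no clique. Otherwise, orthogonalize the basis without normalizing, and rescale by powers of two. This gives a rational matrix $A$ whose columns span $V$, are pairwise orthogonal, and have lengths in $[n,2n]$. Its rows are the input points. For a unit normal $x$, the vector $Ax$ of signed distances lies in $V$ and has length in $[n,2n]$. Let $\theta=n^{1/2-\eps'}\ge1$.

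If there is no clique, then by flatness every hyperplane has more than $n^{1-\eps'}$ points at distance at least $\theta$.

If there is a clique, then some hyperplane contains all but $q\le\sqrt n$ of the points, and these are at distance at most $2n/\sqrt q$. Since $2n/\sqrt q\ge\theta$, the cost of this hyperplane is at most
\[
q\,C\Bigl(\frac{2n}{\theta\sqrt q}\Bigr)^pM(\theta)\le4C\,q^{1-p/2}\,n^{p/2+2\eps'}M(\theta)\le4C\,n^{1/2+p/4+2\eps'}M(\theta).
\]
The hyperplane found by the algorithm then costs at most $4Cn^{1-2\eps'}M(\theta)<n^{1-\eps'}M(\theta)$. So it has fewer than $n^{1-\eps'}$ points at distance at least $\theta$.

Counting these points decides \textsf{Multicolored Clique} in time $2^{2^{O(R)}}N^{O(1)}$.
\end{proof}

\begin{corollary}\label{cor:dist}
Let $p\in[1,2)$ and $\eps>0$. Unless $\FPT=\Wone$, no polynomial-time algorithm approximates $\Delta_{p\to2}(V)$ within a factor $n^{1/(2p)-1/4-\eps}$.
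\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps'=\eps/3$. In case (i), $\Delta_{p\to2}(V)\ge n^{1/(2p)-1/4}$. In case (ii), every $f\in V$ has $\norm f_p\ge n^{(1-\eps')/p-1/2-\eps'}\norm f_2$, so $\Delta_{p\to2}(V)\le n^{2\eps'}$.
\end{proof}

\section{Algorithm for Hyperplanes}\label{sec:alg}

The following shows that, for $p=1$, the exponent in Theorem~\ref{thm:loss} and Corollary~\ref{cor:dist} is the right one.

\begin{theorem}
For fixed rational $p\in[1,2)$ and $M(x)=|x|^p$, a hyperplane with cost $O(n^{p(2-p)/4})$ times the optimum can be found in polynomial time.
\end{theorem}

\begin{proof}
If $\rank A<d$, the optimum is zero and is found by linear algebra. Otherwise scale $A$ so that its least singular value is $1$. Let $Q=\{x:\norm{Ax}_p\le1\}$, let $x^*$ be a longest vector in $Q$, and let $\rho=\norm{x^*}$. The optimal cost is $\rho^{-p}$, and any nonzero $x\in Q$ is normal to a hyperplane of cost at most $\norm x^{-p}$.

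We consider $n+1$ candidates. The first is a least singular vector scaled to the boundary of $Q$; it has length at least $n^{1/2-1/p}$. The others maximize $\langle g_i,x\rangle$ over $Q$, where $g_1,\ldots,g_n$ are the columns of the pseudo-inverse $A^+$. Let $\rho'$ be the length of the longest candidate.

Since $\norm{A^+}=1$, the vector $v=(A^+)^\top x^*$ has $\norm v_2\le\rho$ and $\norm v_\infty\le\rho'$. With $1/p+1/p'=1$, H\"older's inequality gives
\[
\rho^2=\langle v,Ax^*\rangle\le\norm v_{p'}\le(\rho')^{2/p-1}\rho^{2-2/p}.
\]
So $\rho\le(\rho')^{1-p/2}$, and $(\rho/\rho')^p\le(\rho')^{-p^2/2}\le n^{p(2-p)/4}$. Computing the singular vector and solving the convex programs to within constant factors takes polynomial time, and changes the bound by a constant factor.
\end{proof}

\end{document}
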